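\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{dfn*}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\En}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{A Sharp Geometric Threshold for the Spectral-Gap on Loop Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
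\maketitle

\begin{abstract}
We show that the spectral-gap of Brownian bridges starting at a point $x$ of a closed Riemannian manifold is governed by the stability of the geodesic rays from $x$. If every ray contains a point conjugate to $x$, the Ornstein--Uhlenbeck operator has a gap for every terminal point and every duration. If a single ray is strictly stable, the gap fails for an open set of terminal points. Only the marginally stable case remains undecided. No curvature assumption is made. The second statement extends a counterexample of Eberle, and the two together show that on a fixed manifold, the Poincar\'e inequality for Brownian loops may hold at one base point and fail at another.
\end{abstract}

\section{Introduction}

Conditioning is one of the simplest operations which can destroy a Poincar\'e inequality. Wiener measure on the path space of any closed Riemannian manifold satisfies one \cite{Fang}. Once the endpoint is pinned, the inequality may fail, even on a simply connected manifold \cite{Eb02}. Deciding when it survives is a problem going back to the work of Gross \cite{Gross} on loop groups; see the survey \cite{DrSurvey}. We begin with the relevant definitions.

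Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$, and let $p_t$ be the heat kernel of $\Delta/2$. Given $x,y\in M$ and $T>0$, let $\mu=\mu^T_{x,y}$ be the law of the Brownian bridge $\gamma$ from $x$ to $y$ in time $T$. Let $U_t:\R^n\to T_{\gamma_t}M$ be the stochastic Levi-Civita parallel transport of a fixed orthonormal frame at $x$. Equip $H=H^1_0([0,T];\R^n)$ with the norm $\|h\|^2=\int_0^T|\dot h|^2dt$. The gradient $Df\in H$ of a smooth cylindrical function $f(\gamma_{s_1},\dots,\gamma_{s_k})$ is defined by
\[
\ip{Df}{h}_H=D_hf:=\sum_i\ip{\nabla_if}{U_{s_i}h_{s_i}} .
\]
The form $\En(f)=\int\|Df\|^2d\mu$ is closable \cite{Dr94}. Its closure is a Dirichlet form with domain $\D$, whose generator is the Ornstein--Uhlenbeck operator.

\begin{dfn*}
We say that $\mu$ has a \emph{spectral-gap} if $0$ does not belong to the essential spectrum of the Ornstein--Uhlenbeck operator.
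\end{dfn*}

For loops ($x=y$) on a simply connected manifold, Aida \cite{Ai98} proved that $\En$ vanishes only on constants. In that case the definition amounts to the existence of $\rho>0$ with
\begin{equation}\label{eq:PI}
\rho\,\Var_\mu(f)\le\En(f)\qquad\forall f\in\D .
\end{equation}

\subsection{The Threshold}

Our curvature convention is that $\ip{R(X,Y)Y}{X}$ has the sign of the sectional curvature.

\begin{dfn*}
For a unit vector $v\in T_xM$, let $c_v(s)=\exp_x(sv)$, and set
\[
\kappa(v):=\inf_k\frac{\int_0^\infty\big(|k'|^2-\ip{R(k,c_v')c_v'}{k}\big)ds}{\int_0^\infty|k|^2ds}~,\qquad
\kappa(x):=\max_{v\in T_xM,\ |v|=1}\kappa(v) .
\]
The infimum is over non-zero smooth normal fields along $c_v$ with compact support in $(0,\infty)$.
\end{dfn*}

The maximum exists since $v\mapsto\kappa(v)$ is upper semi-continuous. By Jacobi's theorem, $\kappa(x)<0$ if and only if every geodesic ray from $x$ contains a point conjugate to $x$.

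\begin{thm}[Unstable Rays]\label{thm:gap}
If $\kappa(x)<0$, then $\mu^T_{x,y}$ has a spectral-gap for all $y\in M$ and $T>0$.
\end{thm}

\begin{thm}[One Stable Ray]\label{thm:nogap}
Assume that $\kappa(v)>0$ for a unit vector $v\in T_xM$, and let $T>0$. There exists $\delta>0$ so that $\mu^T_{x,y}$ has no spectral-gap whenever $\liminf_{s\to\infty}d(c_v(s),y)<\delta$.
\end{thm}

Thus, unless $\kappa(x)=0$, all bridges from $x$ have a spectral-gap if and only if $\kappa(x)<0$. We do not decide the critical case $\kappa(x)=0$, and our lower bound on the gap is not explicit. For loops we obtain:

\begin{cor}\label{cor:loops}
Let $M$ be simply connected, let $T>0$, and assume that $\max_x\kappa(x)\ne0$. Then \eqref{eq:PI} holds for $\mu^T_{x,x}$ at every base point $x$ if and only if every geodesic ray in $M$ contains a point conjugate to its origin.
\end{cor}

The hypothesis of Theorem \ref{thm:gap} holds at all points if $\Ric>0$, by Myers' argument, but it allows regions of negative curvature. For instance, it holds everywhere on a Zoll manifold, and at the poles of any rotationally symmetric sphere. The last example has the following consequence.

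\begin{cor}[Dependence on the Base Point]\label{cor:base}
Let $ds^2+F(s)^2d\theta^2$ be a smooth metric of revolution on $S^2$, with a neck at $s=s_*$, meaning that $F'(s_*)=0<F''(s_*)$. For every $T>0$, inequality \eqref{eq:PI} holds for $\mu^T_{x,x}$ if $x$ is a pole, and fails if $x$ lies on the neck.
\end{cor}

\subsection{The Method}

One step of our argument parallels the transference scheme of Barthe and Milman \cite{BM} for a product measure conditioned on finitely many constraints. They first compare the conditioned measure with the free one through a bound $L$ on a relative density, which transfers concentration at a price of $\log L$. They then use convexity to exclude bottlenecks and turn concentration into a spectral-gap.

The first step has an analogue for the bridge, whose density with respect to Wiener measure is bounded once a time interval next to the pinned end is left out. It allows us to describe $\nu=f^2\mu$ as a Brownian motion with drift, and to transfer to $\nu$ both Gaussian concentration and integration by parts. The theorems of \cite{BM} do not supply the second step, since loop space is far from convex. We exclude bottlenecks as follows instead.

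The drift of $\nu$ is essentially a martingale, up to an error controlled by $\En(f)$. A Bochner-type inequality then shows that if the paths of $\nu$ are fast somewhere, a fixed proportion of them is already fast near time $0$. These paths follow a long geodesic from $x$. That geodesic is unstable, and a second variation formula converts its instability into a lower bound on $\En(f)$. The variation used is supported in a very short time interval, so localizing $f$ according to the speed of the path costs almost nothing.

\subsection{Comparison With Previous Works}

Log-Sobolev inequalities with an added potential were proved by Gross \cite{Gross} on loop groups and by Gong and Ma \cite{GM} on general loop spaces. Driver and Lohrenz \cite{DL} need no potential, but they replace the bridge by a heat kernel measure. For the bridge itself, Chen, Li and Wu \cite{CLW10} obtained \eqref{eq:PI} over hyperbolic space, and Aida \cite{Ai15} extended this to a class of manifolds with a pole. It is noted in \cite{Ai15} that no compact simply connected example was known. In the compact case, the results closest to Theorem \ref{thm:gap} are Aida's weak spectral-gap property \cite{Ai98}, Eberle's local gaps \cite{Eb03}, and the weak Poincar\'e inequality of \cite{CLW11}. The latter states that on loops over a simply connected manifold with $\Ric>0$, $\Var_\mu(f)\le s^{-\alpha}\En(f)+s\|f\|_\infty^2$ for every $\alpha>0$ and all small $s$. Theorem \ref{thm:gap} removes both the remainder term and the curvature assumption.

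Eberle's counterexample \cite{Eb02} uses paths winding many times around a closed geodesic near which the curvature is constant and negative. Theorem \ref{thm:nogap} uses the same mechanism, but requires neither a closed geodesic nor a sign on the curvature. The possibility that \eqref{eq:PI} depends on the base point is raised in \cite{CLW11}, and Corollary \ref{cor:base} confirms it. The role of geodesics in the limit $T\to0$, on bounded parts of the path space, is studied in \cite{Eb03,Ai25}. Here $T$ is fixed and the large parameter is the length of the path.

Several of our tools are adapted from earlier work. The description of entropy by a drift is due to F\"ollmer \cite{Fo}, and its use for functional inequalities follows Lehec \cite{Le}. Proposition \ref{prop:second} is a path space form of the commutator computation in Witten's Morse theory \cite{Wi}. Corollary \ref{cor:bochner} is modelled on the Bochner argument of Li and Yau \cite{LY}. Lemma \ref{lem:terminal} is a variant of Aida's Clark--Ocone estimates \cite{Ai00,Ai11}.

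\medskip
Section \ref{sec:drift} studies the drift of $\nu$, and Section \ref{sec:bounded} treats paths of bounded speed. Theorem \ref{thm:gap} is proved in Section \ref{sec:gap}. Theorem \ref{thm:nogap} and the corollaries are proved in Section \ref{sec:nogap}. Auxiliary facts are collected in the Appendix.

\section{Transference from Wiener Measure}\label{sec:drift}

In Sections \ref{sec:drift}--\ref{sec:gap}, the positive constants $c,C$ depend only on $M,x,y,T$. Let $\P$ be Wiener measure from $x$, let $(\F_t)$ be the natural filtration, and let $b=\int U^{-1}\circ d\gamma$ be the anti-development, a Euclidean Brownian motion under $\P$. Tensors along $\gamma$ are always read in the frame $U_t$. For $t<T$, the density
\begin{equation}\label{eq:density}
\frac{d\mu}{d\P}\Big|_{\F_t}=\frac{p_{T-t}(\gamma_t,y)}{p_T(x,y)}
\end{equation}
is bounded. Under $\mu$, the process $b$ has drift $Z_t=\nabla\log p_{T-t}(\cdot,y)(\gamma_t)$.

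\subsection{Integration by Parts}

A \emph{test field} is an adapted $H$-valued process $h$ with $\dot h$ bounded, which vanishes after some deterministic time $t_1<T$. It is \emph{frozen} if for some deterministic $t_0$, it vanishes on $[0,t_0]$ and is $\F_{t_0}$-measurable. Set
\[
a=\dot h+\tfrac12\Ric\,h,\qquad \delta(h)=\int_0^T\ip a{db},\qquad q_t=\int_0^tR(\circ db,h) .
\]
The matrix $q_t$ is skew-symmetric, and in It\^o form $dq=R(db,h)+O(|h|)dt$.

\begin{lem}\label{lem:ibp}
For every $F\in\D$ and every test field $h$, $\int D_hF\,d\mu=\int F\delta(h)\,d\mu$. If $h$ is frozen, then with $\vartheta=q\dot h+\frac12\Ric\,qh+\frac12(\nabla_h\Ric)h$,
\begin{equation}\label{eq:ibp2}
\int\delta(h)D_hF\,d\mu=\int F\Big(\delta(h)^2-\int_0^T|a|^2dt-\int_0^T\ip\vartheta{db}\Big)d\mu .
\end{equation}
\end{lem}

\begin{proof}
We use the Bismut--Driver variation of Wiener measure (\cite{Dr92}, \cite[Chapter 8]{Hsu}). By the theorems of L\'evy and Girsanov, $b^\theta=\int e^{-\theta q}db+\theta\int a\,dt$ is a Brownian motion under
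\[
\exp\Big(-\theta\int\ip{e^{\theta q}a}{db}-\frac{\theta^2}2\int|a|^2dt\Big)\P .
\]
Its development $(\gamma^\theta,U^\theta)$ is differentiable at $\theta=0$ in every $L^p$, with $\partial_\theta\gamma=Uh$ and $\nabla_\theta U=Uq$. Indeed, the linearized equations are the structure equations $dq=R(\circ db,h)$ and $\partial_\theta\,db=\dot h\,dt-q\circ db$, and the last expression equals $a\,dt-q\,db$. Consequently $\E_\P[\partial_\theta\Theta(b^\theta)]=\E_\P[\Theta\,\delta(h)]$ at $\theta=0$, for every functional $\Theta$ which is $L^2$-differentiable along this variation.

Let $F$ be cylindrical. Take for $\Theta$ the product of $F$ and the density \eqref{eq:density}, at a time later than $t_1$ and than all times appearing in $F$. The density has zero derivative, since $h$ vanishes at that time. This gives the first formula.

For the second, multiply $\Theta$ by $\delta(h)$. A frozen field is unaffected by the variation, because $b^\theta=b$ on $[0,t_0]$. Also $\partial_\theta\Ric=\nabla_h\Ric+\Ric\,q-q\,\Ric$. Hence
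\[
\partial_\theta\delta(h)=\int|a|^2dt+\int\ip{qa+\tfrac12(\partial_\theta\Ric)h}{db}=\int|a|^2dt+\int\ip\vartheta{db} .
\]
All stochastic integrals above have moments of every order under $\mu$, by \eqref{eq:density}. Both formulas therefore extend to $F\in\D$.
\end{proof}

\subsection{The Drift}

Fix a bounded $f\in\D$ with $\int f^2d\mu=1$. Write
\[
\nu=f^2\mu,\qquad I=4\En(f),\qquad \E=\E_\nu,\qquad \E_t=\E_\nu[\,\cdot\,|\F_t] .
\]
For $t<T$, $\nu$ has a bounded density with respect to $\P$ on $\F_t$. Hence $db=dW+w\,dt$ on $[0,T)$, where $W$ is a $\nu$-Brownian motion and $w$ is adapted. Put $u=w-Z$. F\"ollmer's formula \cite{Fo} for the relative entropies on $\F_t$ reads
\begin{equation}\label{eq:follmer}
\mathcal H_t(\nu|\P)=\tfrac12\E\int_0^t|w|^2ds,\qquad \mathcal H_t(\nu|\mu)=\tfrac12\E\int_0^t|u|^2ds .
\end{equation}
Letting $t\uparrow T$ gives $\Ent_\mu(f^2):=\int f^2\log f^2d\mu=\frac12\E\int_0^T|u|^2dt$. Let $r_t$ be a progressive version of $\E_t[2f^{-1}\frac d{dt}(Df)_t]$, so that
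\begin{equation}\label{eq:r}
\E\int_0^T|r|^2dt\le I .
\end{equation}

\begin{lem}\label{lem:mart}
The process $m=w-r$ has a continuous version on $[0,T)$ satisfying
\begin{equation}\label{eq:m}
dm=\sigma\,dW+\tfrac12\Ric\,w\,dt ,
\end{equation}
where $\sigma$ is a predictable matrix with $\E\int_0^t|\sigma|^2ds<\infty$ for $t<T$. For $s\le t<T$,
\begin{align}
|m_s|^2+\E_s\int_s^t|\sigma|^2&\le C\,\E_s\Big(|m_t|^2+\int_s^t|r|^2\Big),\label{eq:back}\\
\E\sup_{[s,t]}|m|^2&\le C\,\E\Big(|m_s|^2+\int_s^t(|\sigma|^2+|r|^2)\Big).\label{eq:forw}
\end{align}
\end{lem}

\begin{proof}
Let $N_t=m_t-\frac12\int_0^t\Ric\,w\,ds$. The first formula of Lemma \ref{lem:ibp} with $F=f^2$ says that $\E\int\ip{\dot h}{N}dt=0$ for all test fields. Take $\dot h=\xi\,(1_J/|J|-1_{J'}/|J'|)$, with $\xi$ bounded and $\F_s$-measurable and $J,J'$ compact intervals in $(s,T)$. It follows that $\E_s[|J|^{-1}\int_JN\,dt]$ does not depend on $J$. As a process in $s$, it is therefore a square-integrable martingale. It equals $N_s$ for almost every $s$, by Lebesgue differentiation in $L^2(\nu)$.

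The martingale representation property is preserved by an absolutely continuous change of measure \cite[III.5.24]{JS}, and \eqref{eq:m} follows. It\^o's formula for $e^{Ct}|m_t|^2$ gives \eqref{eq:back}. The inequalities of Doob and Gronwall give \eqref{eq:forw}.
\end{proof}

\subsection{A Second Variation Inequality}

\begin{prop}\label{prop:second}
For every frozen test field $h$,
\begin{multline}\label{eq:second}
\tfrac12\E\,\delta(h)^2+\E\int_0^T\big(\ip{R(w,h)h}{m}-|a|^2\big)dt\\
\le2\int(D_hf)^2d\mu+\E\int_0^T\ip{q\dot h}{r}dt+C\,\E\int_0^T|h|^2(|m|+|w|+|\sigma|)dt .
\end{multline}
If $\|h\|\le1$, then moreover
\begin{equation}\label{eq:q}
\Big(\E\int_0^T\ip{q\dot h}{r}dt\Big)^2\le C\,I\;\E\Big[\int_0^T|h|^2dt+\Big(\int_0^T|h||w|\,dt\Big)^2\Big].
\end{equation}
\end{prop}

\begin{proof}
With $F=f^2$, the left side of \eqref{eq:ibp2} is at most $\frac12\E\,\delta(h)^2+2\int(D_hf)^2d\mu$. Hence
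\[
\tfrac12\E\,\delta(h)^2\le2\int(D_hf)^2d\mu+\E\int\big(|a|^2+\ip\vartheta w\big)dt .
\]
The process $\ip{qh}m$ vanishes at times $0$ and $t_1$. Its martingale part is a true martingale, since $\sup|q|$, $\sup_{[0,t_1]}|m|$ and $(\int_0^{t_1}|\sigma|^2)^{1/2}$ belong to $L^2(\nu)$. It\^o's formula therefore gives
\[
0=\E\int\Big(\ip{q\dot h}m+\tfrac12\ip{qh}{\Ric\,w}+\ip{R(w,h)h}m+O\big(|h|^2(|m|+|\sigma|)\big)\Big)dt .
\]
On the other hand,
\[
\ip\vartheta w=\ip{q\dot h}r+\ip{q\dot h}m+\tfrac12\ip{qh}{\Ric\,w}+O(|h|^2|w|) .
\]
Combining the three displays proves \eqref{eq:second}. The left side of \eqref{eq:q} is at most $I\,\E\sup|q|^2$ by \eqref{eq:r}, and Doob's inequality concludes.
\end{proof}

\begin{cor}\label{cor:bochner}
Let $\phi$ be a Lipschitz function on $[0,T]$ vanishing at $0$ and near $T$. Then
\[
\E\int_0^T\phi^2|\sigma|^2dt\le C(1+I)\int_0^T\dot\phi^2dt+C\,\E\int_0^T\phi^2|m|^2dt .
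\]
\end{cor}

\begin{proof}
We may assume $\int\dot\phi^2=1$, so that $|\phi|\le\sqrt T$. Write $\Sigma=\E\int\phi^2|\sigma|^2<\infty$ and $A=1+I+\E\int\phi^2|m|^2$. For $h=\phi e_i$, Proposition \ref{prop:second} and $|w|\le|m|+|r|$ give $\E\,\delta(h)^2\le C(A+\sqrt\Sigma)$. Integrating $\ip{\dot h}m$ by parts using \eqref{eq:m},
\[
\delta(h)=\int\ip{a-\sigma^{T}h}{dW}+\int\ip{\dot h}r\,dt .
\]
Hence $\E\int|\sigma^Th|^2dt\le3\,\E\,\delta(h)^2+C(1+I)$. Summing over $i$ yields $\Sigma\le C(A+\sqrt\Sigma)$, and so $\Sigma\le CA$.
\end{proof}

\section{Paths of Bounded Speed}\label{sec:bounded}

Fix $\eps>0$, less than half the injectivity radius, so that $\|\Hess\frac12d(z,\cdot)^2-\Id\|_{op}\le\frac18$ on $B(z,2\eps)$ for all $z\in M$. By Theorem \ref{thm:MS}, there is $\Lambda_0\ge\max(1,4/T)$ such that
\begin{equation}\label{eq:hess}
\big\|t\big(\tfrac12\Ric-\Hess\log p_t(\cdot,y)\big)-\Id\big\|_{op}\le\tfrac14\quad\text{on }\overline B(y,\eps),\quad\text{for }t\le1/\Lambda_0 .
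\end{equation}
We measure the speed of a path using
\[
\omega_\Lambda(\gamma):=\sup\{d(\gamma_s,\gamma_t)\;;\;|t-s|\le1/\Lambda\} .
\]
Throughout this section, $\Lambda\ge\Lambda_0$ and $f$ \emph{vanishes outside} $\{\omega_\Lambda\le\eps\}$.

\subsection{Bounds on the Drift}

\begin{lem}\label{lem:speed}
If $0<\tau\le1/\Lambda$ and $t+\tau<T$, then
\[
|m_t|^2\le C\tau^{-2}+C\tau^{-1}\,\E_t\int_t^{t+\tau}|r|^2ds .
\]
\end{lem}

\begin{proof}
Let $V=\nabla\frac12d(\gamma_t,\cdot)^2$. During $[t,t+\tau]$ the path stays in $\overline B(\gamma_t,\eps)$, so the drift of $\ip{V(\gamma_s)}{m_s}$ is
\[
\ip{\nabla_wV}m+O(|m|+|w|+|\sigma|)\ge\tfrac14|m|^2-C(1+|r|^2+|\sigma|) .
\]
Put $Y(s)=\E_t|m_s|^2$ and $A=1+\E_t\int_t^{t+\tau}|r|^2$. Integrating over $[s,s']\subset[t,t+\tau]$ and using \eqref{eq:back} on both sides,
\[
(s'-s)\,Y(s)\le C\big(\sqrt{Y(s')}+A\big) .
\]
With $s_k=t+\tau(1-2^{-k})$, this implies $Y(s_k)\le\frac18Y(s_{k+1})+C4^k(\tau^{-2}+A/\tau)$. The sequence $Y(s_k)$ is almost surely bounded, by \eqref{eq:back}. Iterating proves the claim.
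\end{proof}

\begin{lem}\label{lem:terminal}
$\displaystyle\E\int_{T-1/\Lambda}^T|u|^2dt\le5I$.
\end{lem}

\begin{proof}
The heat equation and Bochner's commutation formula give
\[
dZ=\Hess\log p_{T-t}\,(db-Z\,dt)+\tfrac12\Ric\,Z\,dt .
\]
Hence $v=m-Z=u-r$ has drift $Bu$ under $\nu$, where $B=\frac12\Ric-\Hess\log p_{T-t}$. For $t\ge T-1/\Lambda$ we have $d(\gamma_t,y)\le\eps$, and \eqref{eq:hess} yields
\[
\frac d{dt}\big[(T-t)\E|v|^2\big]\ge\E\big[2\ip uv-|v|^2-\tfrac12|u||v|\big]\ge\E\big[\tfrac14|u|^2-\tfrac54|r|^2\big].
\]
Since $\E\int_0^T|v|^2dt<\infty$, we have $\liminf_{t\uparrow T}(T-t)\E|v_t|^2=0$. Now integrate and use \eqref{eq:r}.
\end{proof}

\subsection{Entropy and Concentration Transference}

\begin{prop}\label{prop:transfer}
There is $C_\Lambda<\infty$, independent of $f$, such that
\begin{equation}\label{eq:localLSI}
\Ent_\mu(f^2)\le C_\Lambda(1+I) .
\end{equation}
Moreover, for $\tau\le1/(2\Lambda)$, the variable $\xi_\tau:=\sup_{s\le\tau}\big(d(\gamma_s,x)+d(\gamma_{T-s},y)\big)$ satisfies
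\begin{equation}\label{eq:ends}
\E\,\xi_\tau^2\le C\tau(\Lambda+I) .
\end{equation}
\end{prop}

\begin{proof}
On $[0,T-1/\Lambda]$, $Z$ is bounded in terms of $\Lambda$, and Lemma \ref{lem:speed} gives $\E|m_t|^2\le C(\Lambda^2+\Lambda I)$. Since $u=m+r-Z$, \eqref{eq:localLSI} follows from \eqref{eq:follmer} and Lemma \ref{lem:terminal}.

For \eqref{eq:ends} we use the entropy inequality $\E_\nu X\le\mathcal H(\nu|\nu')+\log\E_{\nu'}e^X$, together with the Gaussian concentration of Brownian motion from any point $z$:
\begin{equation}\label{eq:gauss}
\E_{\P_z}\exp\Big(\frac c\tau\sup_{s\le\tau}d(\gamma_s,z)^2\Big)\le2,\qquad\tau\le1 .
\end{equation}
The above bound on $m$ and \eqref{eq:follmer} give $\mathcal H_\tau(\nu|\P)\le C(\Lambda+I)$, which handles the initial end.

For the terminal end, let $\nu'$ agree with $\nu$ up to time $T-1/\Lambda$ and continue as a Brownian bridge to $y$. By the chain rule and Lemma \ref{lem:terminal}, $\mathcal H(\nu|\nu')\le\frac52I$. The second half of a bridge of duration $1/\Lambda$, read backwards, has density at most
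\[
L=\sup p_{1/(2\Lambda)}\big/\inf p_{1/\Lambda}\le e^{C\Lambda}
\]
with respect to $\P_y$, by the Gaussian bounds on the heat kernel. So \eqref{eq:gauss} transfers to the reversed path under $\nu'$, with $2$ replaced by $2L$. The entropy inequality completes the proof.
\end{proof}

\section{Spectral-Gap When All Rays Are Unstable}\label{sec:gap}

Let $\Pi_\Lambda$ be the orthogonal projection of $H$ onto the fields supported in $[0,\Lambda^{-1/2}]$. The main estimate is the following.

\begin{prop}\label{prop:main}
Assume that $\kappa(x)<0$. There exist $c_1>0$ and $\Lambda_1\ge\Lambda_0$ so that for all $\Lambda\ge\Lambda_1$, and all bounded $f\in\D$ vanishing outside $\{\omega_\Lambda\le\eps,\ \omega_{\Lambda/2}\ge\eps/2\}$,
\[
c_1\int f^2d\mu\le\int\|\Pi_\Lambda Df\|^2d\mu+\Lambda^{-1/2}\En(f) .
\]
\end{prop}

We may normalize $\int f^2d\mu=1$ and assume that $I\le\sqrt\Lambda$, since otherwise the claim holds with $c_1=1/4$. These assumptions are in force in the next two subsections. We set
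\[
\tau=\Lambda^{-5/4},\qquad Y(t)=\E|m_t|^2,
\]
and $o(1)$ denotes a quantity tending to $0$ as $\Lambda\to\infty$, uniformly in $f$.

\subsection{Propagating the Speed Back to the Base Point}

Lemma \ref{lem:speed} gives $Y\le C\tau^{-2}$ on $[0,T-\tau/2]$. For $t\in[\tau,T-\tau]$, apply Corollary \ref{cor:bochner} to the trapezoidal function which is supported in $[0,t+\tau/2]$ and equals $1$ on $[\tau,t]$. Since $\int\dot\phi^2=3/\tau$, we obtain
\begin{equation}\label{eq:sigma}
\E\int_\tau^t|\sigma|^2ds\le C\Lambda^{7/4}+C\int_\tau^tY(s)\,ds .
\end{equation}

\begin{lem}\label{lem:fast}
There exist $c_2,C_2>0$ such that $\nu(c_2\Lambda\le|m_\tau|\le C_2\Lambda)\ge c_2$ for all large $\Lambda$.
\end{lem}

\begin{proof}
Embed $M$ in a Euclidean space. Then $\gamma$ is the sum of a martingale $N$ with bounded coefficients and a drift of size $O(1+|m|+|r|)$. Treating the first and last $\tau$ units of time separately, we have $\nu$-almost surely
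\[
\frac\eps2\le\omega_{\Lambda/2}\le4\xi_\tau+C\sup_{|t-s|\le2/\Lambda}|N_t-N_s|+\frac C\Lambda\Big(1+\sup_{[\tau,T-\tau]}|m|\Big)+\Big(\frac C\Lambda\int_0^T|r|^2dt\Big)^{1/2}.
\]
The first and last terms are $o(1)$ in $L^2(\nu)$, by \eqref{eq:ends} and \eqref{eq:r}. The second has fourth moment $O(1/\Lambda)$, by Burkholder's inequality on $O(\Lambda)$ intervals. Hence $\E\sup_{[\tau,T-\tau]}|m|^2\ge c\Lambda^2$.

On the other hand, \eqref{eq:forw}, \eqref{eq:sigma} and Gronwall's lemma give
\[
\E\sup_{[\tau,T-\tau]}|m|^2\le C\big(Y(\tau)+\Lambda^{7/4}\big).
\]
Thus $Y(\tau)\ge c\Lambda^2$. Finally, Lemma \ref{lem:speed} with a window of length $1/\Lambda$ gives $|m_\tau|^2\le C'\Lambda^2+X$, where $X\ge0$ and $\E X\le C\Lambda^{3/2}$. The event $\{|m_\tau|^2>2C'\Lambda^2\}$ therefore contributes at most $2\E X=o(\Lambda^2)$ to $Y(\tau)$. The claim follows with $C_2=\sqrt{2C'}$ and $c_2$ small.
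\end{proof}

\subsection{Exploiting the Conjugate Point}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Given an orthonormal frame $U$ and a unit vector $e\in\R^n$, let $U^e(s)$ be the parallel transport of $U$ along the geodesic with initial velocity $Ue$. Every geodesic from $x$ has a segment on which the index form takes a negative value, and this is an open condition on $(U,e)$. By compactness, there exist $L_0,d_0,c_0>0$ and finitely many smooth functions $k:\R\to\R^n$, supported in $[0,L_0]$ and with $\int|k'|^2=1$, having the following property. For every frame $U$ over $\overline B(x,d_0)$ and every $e$, one of these functions satisfies
\begin{equation}\label{eq:unstable}
\int_0^{L_0}\ip{R_{U^e(s)}(e,k)k}e\,ds\ge1+c_0 .
\end{equation}

Let $\Gamma=\{c_2\Lambda\le|m_\tau|\le C_2\Lambda,\ d(\gamma_\tau,x)\le d_0\}$. By Lemma \ref{lem:fast} and \eqref{eq:ends}, $\nu(\Gamma)\ge c_2/2$ for large $\Lambda$. On $\Gamma$, write $m_\tau=\lambda e$ with $\lambda>0$ and $|e|=1$. Take the first $k$ in the list satisfying \eqref{eq:unstable} for $(U_\tau,e)$, and set
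\[
h_t=\lambda^{-1/2}k(\lambda(t-\tau)),\qquad \bar U_t=U_\tau^e(\lambda(t-\tau)) .
\]
Off $\Gamma$, set $h=0$. Then $h$ is a frozen test field with $\|h\|=1_\Gamma$ and $|h|^2\le C/\Lambda$. It is supported in $J=[\tau,\tau+L_0/(c_2\Lambda)]$, which lies in $[0,\Lambda^{-1/2}]$ for large $\Lambda$. By scaling,
\begin{equation}\label{eq:gain}
\E\int_J\ip{R_{\bar U_t}(m_\tau,h)h}{m_\tau}dt\ge(1+c_0)\nu(\Gamma),\qquad\E\int_J|a|^2dt=\nu(\Gamma)+o(1) .
\end{equation}

We now show that the path follows this geodesic. Lemma \ref{lem:speed} gives $Y\le C\Lambda^2$ on $J$. Together with \eqref{eq:sigma}, this yields
\begin{equation}\label{eq:J}
\E\int_J(|m|^2+|w|^2)dt\le C\Lambda,\qquad\E\int_J|\sigma|^2dt\le C\Lambda^{7/4}.
\end{equation}
Using \eqref{eq:m} and \eqref{eq:r}, we deduce
\begin{equation}\label{eq:close}
\E\int_J\big(|m-m_\tau|^2+|w-m_\tau|^2\big)dt\le C\Lambda^{3/4}.
\end{equation}
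Embed the frame bundle in a Euclidean space, and let $\mathsf H(U)e$ be the horizontal lift of $Ue$. Then
\[
d(U-\bar U)=\mathsf H(U)\,dW+\Big(O(1)+\mathsf H(U)(w-m_\tau)+\big(\mathsf H(U)-\mathsf H(\bar U)\big)m_\tau\Big)dt .
\]
Since $|m_\tau||J|\le C$ on $\Gamma$, Gronwall's lemma and \eqref{eq:close} give $\E\,1_\Gamma\sup_J|U-\bar U|^2\le C\Lambda^{-1/4}$.

Consequently, the first expectation in \eqref{eq:gain} differs from $\E\int_J\ip{R(w,h)h}m\,dt$ by at most
\[
\frac C\Lambda\,\E\,1_\Gamma\int_J\Big(\Lambda|w-m_\tau|+\Lambda|m-m_\tau|+|w-m_\tau||m-m_\tau|+\Lambda^2|U-\bar U|\Big)dt\le C\Lambda^{-1/8}.
\]
By \eqref{eq:q} and \eqref{eq:J}, the last two terms of \eqref{eq:second} are $O(\Lambda^{-1/4})$ and $O(\Lambda^{-5/8})$, respectively. Proposition \ref{prop:second} thus gives
\[
\frac{c_0c_2}2\le c_0\,\nu(\Gamma)\le2\int(D_hf)^2d\mu+o(1)\le2\int\|\Pi_\Lambda Df\|^2d\mu+o(1),
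\]
as required.
\end{proof}

\subsection{Summing over the Speeds}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $\alpha:\R\to[0,\pi/2]$ be Lipschitz, equal to $0$ below $\eps/2$ and to $\pi/2$ above $\eps$. Put $\alpha_j=\alpha(\omega_{2^j})$. Given $k\ge1$ with $2^k\ge\Lambda_1$, define
\[
\eta_j=\cos\alpha_j\prod_{k\le i<j}\sin\alpha_i,\qquad j\ge k .
\]
For every continuous path, $\alpha_j=0$ eventually, so $\sum_{j\ge k}\eta_j^2=1$. The function $\eta_j$ is $Cj$-Lipschitz for the uniform distance. A field $h\in H$ supported in $[0,t]$ satisfies $\sup|h|^2\le t\|h\|^2$. Lemma \ref{lem:lip} therefore gives
\[
\|\Pi_{2^j}D\eta_j\|^2+2^{-j/2}\|D\eta_j\|^2\le Cj^22^{-j/2}.
\]
Let $f\in\D$ be bounded. For $j>k$, Proposition \ref{prop:main} applies to $f\eta_j$ with $\Lambda=2^j$, and gives
\[
c_1\int f^2\eta_j^2d\mu\le4\int\eta_j^2\|Df\|^2d\mu+Cj^22^{-j/2}\int f^2d\mu .
\]
Summing over $j>k$ and fixing $k$ large, we get
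\begin{equation}\label{eq:outer}
\int f^2(1-\eta_k^2)\,d\mu\le\frac4{c_1}\En(f)+\frac14\int f^2d\mu .
\end{equation}
The function $f\eta_k$ vanishes outside $\{\omega_{2^k}\le\eps\}$. The entropy of a probability density supported in a set $A$ is at least $\log(1/\mu(A))$, so \eqref{eq:localLSI} implies
\[
\log\frac1{\mu(f\ne0)}\int f^2\eta_k^2\,d\mu\le C_k\Big(\En(f)+\int f^2d\mu\Big).
\]
Combining this with \eqref{eq:outer}, we find that $\int f^2d\mu\le C\En(f)$ whenever $\mu(f\ne0)\le e^{-4C_k}$. Lemma \ref{lem:small} concludes the proof.
\end{proof}

\section{Absence of Spectral-Gap Along a Stable Ray}\label{sec:nogap}

Assume that $\kappa=\kappa(v)>0$. We show that paths which follow $c_v$ for a length $\ell\gg1$ form a bottleneck. The barrier around them has height of order $\ell$, while the logarithm of their probability is of order $-\ell^2$. We therefore need to compute this probability up to a factor $e^{\delta\ell}$, for small $\delta$. In this section, constants may depend on $M,v,T$, but not on $\ell$ or $\delta$ unless indicated.

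\subsection{An Approximate Solution in a Tube}

Use a parallel normal frame along $c_v$. Write $R(s)$ for the matrix of $R(\cdot,c_v')c_v'$, and $\Ind_s$ for the index form on $[s,\infty)$.

\begin{lem}\label{lem:riccati}
There exist $s_0>0$ and smooth symmetric matrices $S(s),G(s)$ on $[-s_0,\infty)$, bounded together with their derivatives, such that
\[
S'+S^2+R=0,\qquad G'+SG+GS=-\Id,\qquad G\ge c\,\Id .
\]
\end{lem}

\begin{proof}
Since $R'$ is bounded, translating test fields shows that $\Ind_{-2s_0}(k)\ge\frac\kappa2\int|k|^2$ on $H^1_0(-2s_0,\infty)$, for small $s_0$. As $R$ is bounded, this form is coercive for the $H^1$ norm. By the Lax--Milgram lemma, every initial value at $-2s_0$ extends uniquely to a Jacobi field $\mathcal J\in H^1(-2s_0,\infty)$. Both $\mathcal J$ and $\mathcal J'$ tend to $0$ at infinity, so $\Ind_s(\mathcal J)=-\ip{\mathcal J'(s)}{\mathcal J(s)}$.

If $\mathcal J(s)=0$, coercivity forces $\mathcal J\equiv0$. Hence $\mathcal J'=S\mathcal J$ defines a matrix $S$, which solves the Riccati equation. It is symmetric because the Wronskian of two such fields is constant and vanishes at infinity.

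The field $\mathcal J$ minimizes $\Ind_s$ among fields with the same value at $s$, so $\Ind_s(\mathcal J)\le C|\mathcal J(s)|^2$. For $s\ge-s_0$, extending $\mathcal J|_{[s,\infty)}$ linearly to zero on $[s-s_0,s]$ gives
\[
\frac\kappa2\int_s^\infty|\mathcal J|^2\le\Ind_s(\mathcal J)+C|\mathcal J(s)|^2 .
\]
Therefore $S$ is bounded, and so is the matrix $G$ defined by $\ip{G(s)\mathcal J(s)}{\mathcal J(s)}=\int_s^\infty|\mathcal J|^2$. Differentiating this identity gives the equation for $G$. The bound on $S$ gives $G\ge c\,\Id$, and the two equations bound all derivatives.
\end{proof}

Let $\pi(s,z)=\exp_{c_v(s)}(z)$, for small $z\in\R^{n-1}$, and equip the tube $\{(s,z)\}$ with the pulled-back metric. The map $\pi$ need not be injective, but on a thinner tube it is an isometry on balls of a fixed radius. The metric coefficients have uniformly bounded derivatives, and
\[
g^{ss}=1+\ip{R(s)z}z+O(|z|^3),\qquad g^{si}=O(|z|^2),\qquad g^{ij}=\delta_{ij}+O(|z|^2).
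\]
For $\lambda=\ell/T\ge1$, define
\[
\varphi=s+\tfrac12\ip{Sz}z,\qquad\varrho=\ip{Gz}z^{1/2},\qquad\Phi=\lambda\varphi-\tfrac12\int_0^s\tr S,
\]
and let $\mathcal N(\Psi)=\frac12\Delta\Psi+\frac12|\nabla\Psi|^2-\frac12\lambda^2$. By Lemma \ref{lem:riccati}, $\varrho$ is comparable to $|z|$, and for small $\varrho$,
\[
|\nabla\varphi|^2=1+O(\varrho^3),\qquad\Delta\varphi=\tr S+O(\varrho),\qquad\ip{\nabla\varphi}{\nabla\varrho^2}\le-c\varrho^2 .
\]
The two contributions of $\lambda\,\tr S$ to $\mathcal N(\Phi)$ cancel, leaving
\begin{equation}\label{eq:N}
|\mathcal N(\Phi)|\le C(\lambda^2\varrho^3+\lambda\varrho+1).
\end{equation}
Similarly, for $K\ge1$,
\[
\mathcal N(\Phi+K\lambda\varrho^3)\le(C-cK+CK^2\varrho)\lambda^2\varrho^3+CK\lambda\varrho+C .
\]
Fix $K$ large and then $\eps_1$ small. On $\{\varrho\le\eps_1\}$, the functions $\Psi_i=\Phi+iK\lambda\varrho^3$ satisfy
\begin{equation}\label{eq:super}
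\mathcal N(\Psi_i)\le-\lambda^2\varrho^3+C\lambda\varrho+C\le C_3\sqrt\lambda,\qquad i=1,2 .
\end{equation}
We may also assume that $\frac12|\ip{Sz}z|+2K\varrho^3\le s_0/8$ there. Set $\beta=K\eps_1^3/8\le s_0/4$, and
\[
X=\{-s_0<s<\ell+s_0,\ \varrho<\eps_1\},\qquad X'=\{-\tfrac{s_0}2<s<\ell+\tfrac{s_0}2,\ \varrho<\tfrac{\eps_1}2\}.
\]

\subsection{Heat Kernel Estimates}

Write $o=(0,0)$ and $o_\ell=(\ell,0)$, and let $p^X,p^{X'}$ be the Dirichlet heat kernels of the two tubes.

\begin{prop}\label{prop:tube}
Let $A=\exp(\lambda^2T/2-\Phi(o_\ell))$. If $\delta>0$ is small and $\ell\ge\ell_0(\delta)$, then for every $\tilde y$ within distance $\delta$ of $o_\ell$,
\[
p^X_T(o,\tilde y)-p^{X'}_T(o,\tilde y)\le Ae^{-\beta\lambda+C\delta\lambda},\qquad p^{X'}_T(o,\tilde y)\ge Ae^{-C\delta\lambda}.
\]
\end{prop}

\begin{proof}
\emph{Upper bound.} Run Brownian motion $\tilde\gamma$ from $o$, killed on leaving $X$. Let $\zeta$ be its exit time from $X'$, and let $\zeta'$ be its first visit to $\overline B(\tilde y,\delta)\subset X'$ after $\zeta$. For $z$ on the boundary of this ball and $t\le T$, we have $p_t^X(z,\tilde y)\le p_t(\pi z,\pi\tilde y)\le C_\delta$. The strong Markov property gives
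\[
p^X_T(o,\tilde y)-p^{X'}_T(o,\tilde y)\le C_\delta\,\P(\zeta'<T).
\]
By \eqref{eq:super}, the processes
\[
N_i(t)=\exp\big(\Psi_i(\tilde\gamma_t)-(\lambda^2/2+C_3\sqrt\lambda)t\big),
\]
set to $0$ after killing, are supermartingales starting at $1$.

If the exit from $X'$ is through $\varrho=\eps_1/2$, then $N_1(\zeta)=e^{-\beta\lambda}N_2(\zeta)$. If it is through $s=-s_0/2$, then $N_1(\zeta)\le e^{-\beta\lambda}$ for large $\lambda$. By optional stopping, the expectation of $N_1(\zeta')1_{\zeta'<T}$ on these two events is at most $2e^{-\beta\lambda}$. Moreover, $\Psi_1\ge\Phi(o_\ell)-C\delta\lambda$ on $\overline B(\tilde y,\delta)$. If instead the exit is through $s=\ell+s_0/2$, then $\Psi_1(\tilde\gamma_\zeta)\ge\Phi(o_\ell)+\beta\lambda$, and we stop $N_1$ at $\zeta$. Altogether, Markov's inequality gives
\[
\P(\zeta'<T)\le3A\exp\big(-\beta\lambda+C\delta\lambda+C_3T\sqrt\lambda\big),
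\]
which proves the first estimate.

\emph{Lower bound.} Let $t_1=T-\delta$. Consider the diffusion from $o$ with generator $\mathcal A=\frac12\Delta+\nabla\Phi\cdot\nabla$, stopped on leaving $\{-s_0/4<s<\ell,\ \varrho<\lambda^{-2/5}\}$. For a small fixed $\theta>0$,
\[
\mathcal Ae^{\theta\lambda\varrho^2}\le(C\lambda-c\lambda^2\varrho^2)e^{\theta\lambda\varrho^2}\le C\lambda .
\]
So the probability of a lateral exit before $t_1$ is at most $C\lambda e^{-\theta\lambda^{1/5}}$. Until the exit, the coordinate $s$ has drift $\lambda+O(\lambda^{1/5})$ and a martingale part with bounded coefficients. With probability tending to $1$, the diffusion therefore survives until $t_1$ and then lies in
\[
Q=\{|s-\lambda t_1|\le C\lambda^{1/5},\ \varrho\le\lambda^{-2/5}\}.
\]
Along such paths $|\mathcal N(\Phi)|\le C\lambda^{4/5}$, by \eqref{eq:N}. Girsanov's formula gives
\[
\int_Qp^{X'}_{t_1}(o,\cdot)\,e^{\Phi}\,d\mathrm{vol}\ge\tfrac12\exp\big(\lambda^2t_1/2-C\lambda^{4/5}\big).
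\]
Since $\mathrm{vol}(Q)\le1$ for large $\lambda$, some point $z_*\in Q$ satisfies
\begin{equation}\label{eq:point}
\log p^{X'}_{t_1}(o,z_*)\ge\lambda^2t_1/2-\Phi(z_*)-C\lambda^{4/5}.
\end{equation}

Let $l=\ell-s(z_*)=\lambda\delta+O(\lambda^{1/5})$. Moving along the axis, we can join $z_*$ to $\tilde y$ by a curve of length at most $l+2\delta$ which stays at a fixed distance from $\partial X'$. Traverse it at constant speed during $[t_1,T]$, and integrate the Li--Yau inequality (Theorem \ref{thm:LY}) with $\alpha=1+1/\lambda$. For large $\lambda$,
\[
\log\frac{p^{X'}_T(o,\tilde y)}{p^{X'}_{t_1}(o,z_*)}\ge-\frac{\alpha(l+2\delta)^2}{2\delta}-C\delta\lambda\ge-\lambda l+\frac{\lambda^2\delta}2-C\delta\lambda .
\]
Finally, $\Phi(o_\ell)-\Phi(z_*)=\lambda l+O(\delta\lambda)$. Adding \eqref{eq:point} proves the second estimate.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:nogap} and the Corollaries}

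\begin{proof}[Proof of Theorem \ref{thm:nogap}]
Fix $\delta$ so that Proposition \ref{prop:tube} applies and $2C\delta\le\beta/2$. By assumption, there are arbitrarily large $\ell$ for which $y$ has a lift $\tilde y_\ell$ within distance $\delta$ of $o_\ell$. Let $0\le\chi\le1$ equal $1$ on $X'$ and $0$ outside $X$, with Lipschitz constant independent of $\ell$. If $\gamma$ lifts through $\pi$ to a path $\tilde\gamma$ from $o$ to $\tilde y_\ell$, set $f_\ell(\gamma)=\min_t\chi(\tilde\gamma_t)$. Otherwise set $f_\ell(\gamma)=0$.

If $f_\ell(\gamma)>0$, every path from $x$ to $y$ within a fixed uniform distance of $\gamma$ has a lift, at the same pointwise distance from $\tilde\gamma$. Hence the functions $f_\ell$ are uniformly Lipschitz. Since $\pi$ is a local isometry, Lemma \ref{lem:lip} and Proposition \ref{prop:tube} give
\[
\frac{\En(f_\ell)}{\int f_\ell^2d\mu}\le C\,\frac{\mu(0<f_\ell<1)}{\mu(f_\ell=1)}\le C\,\frac{p^X_T(o,\tilde y_\ell)-p^{X'}_T(o,\tilde y_\ell)}{p^{X'}_T(o,\tilde y_\ell)}\le Ce^{-\beta\lambda/2}.
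\]
Lifts are unique, so distinct points $\tilde y_\ell$ give functions which are non-zero on disjoint sets. We have produced an orthonormal sequence whose energies tend to $0$. Thus $0$ lies in the essential spectrum.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:loops}]
If $\max_x\kappa(x)<0$, apply Theorem \ref{thm:gap} and Aida's theorem. Otherwise $\kappa(v)>0$ for some $v$. The function $\kappa$ is upper semi-continuous and non-decreasing along the geodesic flow, so it is at least $\kappa(v)$ on the $\omega$-limit set of $v$. This compact invariant set contains a recurrent vector, by Birkhoff's theorem. Theorem \ref{thm:nogap} applies to that vector, with $x=y$ its base point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:base}]
The geodesics from a pole are the meridians, and along each of them the other pole is conjugate. So Theorem \ref{thm:gap} applies at the poles. The neck is a closed geodesic along which the Gauss curvature equals $-F''(s_*)/F(s_*)<0$. Its unit tangent vectors therefore have $\kappa(v)>0$, and Theorem \ref{thm:nogap} applies with $y=x$.
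\end{proof}

\section*{Appendix}
\renewcommand{\thesection}{A}
\setcounter{thm}{0}\setcounter{equation}{0}\setcounter{subsection}{0}

\subsection{Two facts about the heat kernel}

\begin{thm}[Malliavin--Stroock \cite{MS}]\label{thm:MS}
As $t\downarrow0$, $t\,\Hess\log p_t(\cdot,y)\to-\Hess\frac12d(\cdot,y)^2$, uniformly on compact sets disjoint from the cut locus of $y$.
\end{thm}

\begin{thm}[Li--Yau \cite{LY}]\label{thm:LY}
Let $u>0$ solve $\partial_tu=\frac12\Delta u$ on $B(z,2r)\times(0,T]$, where $B(z,2r)\subset M$. Then for $1<\alpha\le2$, on $B(z,r)\times[T/2,T]$,
\[
|\nabla\log u|^2-2\alpha\,\partial_t\log u\le\frac{C(M,r,T)}{\alpha-1}.
\]
\end{thm}

\subsection{Two facts about the Dirichlet form}

\begin{lem}\label{lem:lip}
Let $\eta$ be $L$-Lipschitz for the uniform distance on paths from $x$ to $y$. Then $\eta\in\D$, and almost surely $|D_h\eta|\le L\sup_t|h_t|$ for all $h\in H$. Moreover, $D\eta=0$ almost everywhere on each level set of $\eta$.
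\end{lem}

\begin{proof}
The first assertion holds for $\gamma\mapsto L\,d(\gamma_s,z)$, by smoothing. The gradient bound describes a closed, bounded, convex subset of $H$. It is therefore preserved under finite maxima and minima and, by weak compactness, under bounded pointwise limits. It remains to write
\[
\eta(\gamma)=\inf_j\sup_{s\in\mathbb Q\cap(0,T)}\big(\eta(\gamma^j)+L\,d(\gamma_s,\gamma^j_s)\big)
\]
for a dense sequence $(\gamma^j)$. The last assertion is the usual locality property of the gradient.
\end{proof}

The next lemma rests on Miclo's work \cite{Mi}, in the form given by Wang \cite[Theorem 2.1]{Wa}. Let $P$ be a symmetric Markov operator on $L^2(\mu)$. Then $1$ lies outside the essential spectrum of $P$ if and only if, for some $N$,
\[
\inf_{A_1,\dots,A_N}\ \max_i\ \frac{\ip{1_{A_i}}{(1-P)1_{A_i}}}{\mu(A_i)}>0,
\]
the infimum being over disjoint sets of positive measure.

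\begin{lem}\label{lem:small}
Let $\theta,c\in(0,1)$. Assume that $\En(f)\ge c\int f^2d\mu$ for all bounded $f\in\D$ with $\mu(f\ne0)\le\theta$. Then $\mu$ has a spectral-gap.
\end{lem}

\begin{proof}
Let $\mathcal L\ge0$ be the operator associated with $\En$, and let $P=(1+\mathcal L)^{-1}$. Given $A$ with $\mu(A)\le\theta/2$, put $g=P1_A$ and $f=(g-\frac12)_+$. Then $\mu(f\ne0)\le\theta$, and $f+(1-g)\ge\frac12$. Hence
\[
\ip{1_A}{(1-P)1_A}=\En(g)+\|1_A-g\|_2^2\ge c\int_A\big(f^2+(1-g)^2\big)d\mu\ge\frac c8\,\mu(A).
\]
Among any $N\ge2/\theta$ disjoint sets, one has measure at most $\theta/2$. So $1$ is outside the essential spectrum of $P$, and $0$ is outside that of $\mathcal L$.
\end{proof}

\end{document}
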